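\documentclass{article}

\usepackage{amsmath,amssymb,theorem}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obser}[teo]{Remark}
\newtheorem{parra}[teo]{}}
\def\demo{\noindent \textit{Proof: }}
\def\qed{\hspace*{\fill}$\square$\medskip}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Td}{Td}
\def\ch{\mathrm{ch}}
\def\td{\mathfrak{td}}
\def\ns{\mathfrak{s}}
\def\one{\mathbf{1}}
\def\AA{\mathbb{A}} \def\FF{\mathbb{F}} \def\GG{\mathbb{G}} \def\LL{\mathbb{L}}
\def\PP{\mathbb{P}} \def\QQ{\mathbb{Q}} \def\ZZ{\mathbb{Z}}
\def\K{\mathcal{K}} \def\HH{\mathcal{H}} \def\O{\mathcal{O}}
\def\SH{\mathbf{SH}}
\def\MGL{\mathrm{MGL}} \def\KGL{\mathrm{KGL}} \def\kgl{\mathrm{kgl}}
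\def\HZ{\mathrm{H}}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title{Integral Riemann-Roch for homotopy invariant $K$-theory and proper lci morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish a Riemann-Roch formula in integral motivic cohomology for the homotopy
invariant $K$-theory of quasi-compact quasi-separated schemes. It holds for every proper
local complete intersection morphism, projective or not, in any characteristic. On
connective $K$-theory the denominators are optimal in every relative dimension. In terms
of ordinary Chern classes they are optimal in relative dimension at least $-2$.

The proof has two parts. We lift the Chern character to an integral morphism of modules
over algebraic cobordism, and we use smooth affine charts to identify the motivic Gysin
morphism with the direct image of perfect complexes.
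\end{abstract}

\tableofcontents

\section*{Introduction}

For a proper morphism $f\colon Y\to X$ of smooth quasiprojective varieties and
$a\in K_0(Y)$, Grothendieck proved the identity
$$
\ch(f_*a)=f_*\bigl(\Td(T_f)\cdot \ch(a)\bigr)
$$
in the rational Chow ring of $X$ (\cite{BS}). It was carried over to projective local
complete intersection (lci) morphisms in \cite{SGA6} and to higher $K$-theory in
\cite{Gil}. Navarro \cite[3.10]{Nav} proved it for homotopy invariant $K$-theory $KH$,
rational motivic cohomology, and projective lci morphisms of finite dimensional noetherian
schemes. Here we remove the two main restrictions of that theorem: the morphism need not
be projective, and the coefficients are the integers.

The question of projectivity goes back to \cite[XIV.2]{SGA6}. It was settled for $K_0$ of
varieties in \cite{FG}, and for higher $K$-theory of smooth schemes over a base in
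\cite{NN}. Riemann-Roch formulas for motivic Gysin morphisms were obtained in \cite{Deg}
for smoothable lci morphisms and in \cite{Kha} for quasi-smooth morphisms of derived
stacks. To read them as statements about $Rf_*$ one has to compare the two direct images.
I know of such comparisons for $G$-theory over a regular base (\cite{Jin}) and for finite
syntomic morphisms (\cite[\S 6]{HJNTY}), but not for a general proper lci morphism to a
singular scheme.

As for torsion, regular immersions are covered by the Riemann-Roch without denominators
(see \cite{Nav2} for singular schemes). For general morphisms the best result I know is
due to Pappas \cite{Pap}. Put
$$
D_r=\prod_{p\ \mathrm{prime}}p^{\lfloor r/(p-1)\rfloor}\quad (r\geq 0),\qquad D_r=1\quad (r<0),
$$
and write $\ch_n=\ns_n/n!$ and $\Td_r=\td_r/D_r$, where $\ns_n$ and $\td_r$ are integral
polynomials in the Chern classes. Pappas showed that in relative dimension $d\geq0$ the
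codimension $n$ part of the formula holds integrally once it is multiplied by $D_{n+d}$.
For $d<0$ he multiplies by $D_n$. His theorem concerns $K_0$ of smooth quasiprojective
varieties in characteristic zero, and it rests on resolution of singularities and weak
factorization. In positive characteristic Matsumoto \cite{Mat} has a version whose
denominators depend on a projective embedding. Our main result is the following. Schemes
are only assumed to be quasi-compact and quasi-separated.

\medskip

\noindent \textbf{Theorem:} \emph{Let $f\colon Y\to X$ be a proper lci morphism of relative
dimension $d$ and let $n,i\geq 0$. Let $N$ be the least common multiple of $n!$ and $D_m$,
where $m=\max(n+d,n-2)$. Then the square
$$
\xymatrix{
KH_i(Y)\ar[r]^{Rf_*}\ar[d]_{N(\Td(T_f)\ch)_{n+d}}& KH_i(X)\ar[d]^{N\ch_n}\\
H^{2(n+d)-i}_{\mathcal M}(Y,\ZZ(n+d))\ar[r]^-{f_*}& H^{2n-i}_{\mathcal M}(X,\ZZ(n))}
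$$
commutes. Explicitly, every $a\in KH_i(Y)$ satisfies
$$
\frac{N}{n!}\,\ns_n(Rf_*a)=f_*\Bigl(\sum_{j+k=n+d}\frac{N}{j!\,D_k}\,\td_k(T_f)\cdot\ns_j(a)\Bigr).
$$}

\noindent For $d\geq-1$ we have $N=D_{n+d}$. For $d\geq -2$ no smaller integer is possible
(Proposition \ref{sharp}). We deduce the theorem from a statement on connective $K$-theory
$\kgl$, whose denominators are optimal for every $d$.

\medskip

\noindent \textbf{Theorem:} \emph{There are stable operations
$\theta_r\colon \kgl^{2q-i,q}(X)\to H^{2(q+r)-i}_{\mathcal M}(X,\ZZ(q+r))$, equal to
$D_r\ch_{q+r}$ modulo torsion when $i\geq 0$, such that
$$
\theta_r(f_*x)=f_*\Bigl(\sum_{j+k=r}\frac{D_r}{D_jD_k}\,\td_k(T_f)\cdot\theta_j(x)\Bigr)
$$
for every proper lci morphism $f\colon Y\to X$ and every class $x$ on $Y$, of any bidegree.}

\medskip

The operations $\theta_r$ are motivic analogues of the integral classes of Adams
\cite{Ada61}. Those classes were used for an integral Riemann-Roch theorem in topology by
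Madsen \cite{Mad}, and their algebraic counterpart on Chow groups was studied by Haution
\cite{Hau}. We construct all the $\theta_r$ at once, as a morphism of $\MGL$-modules. The
construction uses Spitzweck's description of $\kgl$ as a quotient of $\MGL$
(\cite{Spi10}) and the Hopkins-Morel theorem over $\ZZ$, which is proved in a recent
preprint of Bachmann and Hopkins \cite{BH}. For $\QQ$-schemes \cite{Hoy15} suffices, and
neither Section 2 nor the rational formula uses this input.

To dispense with projectivity we prove a variant of Jouanolou's trick that needs no ample
line bundles: every scheme is a stable motivic retract of an affine scheme which is smooth
over it. The key input is the theorem on affine \'etale neighborhoods of \cite{AHHR}.

Two questions are left open. For $d\leq -3$ I do not know whether the first theorem holds
with $m=n+d$. Also, although the results apply to algebraic $K$-theory through $K\to KH$,
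their target is the $\AA^1$-invariant motivic cohomology. We do not treat the finer non
$\AA^1$-invariant theory, nor the $\gamma$-graded ring of a singular scheme.

Section 1 fixes the spectra we use and constructs the integral Chern character. Section 2
defines Gysin morphisms for all proper lci morphisms and compares them with $Rf_*$. Section
3 contains the Riemann-Roch theorems, their optimality and some applications, among them
one to relative cohomology.

\section{Stable homotopy}

Throughout, schemes are quasi-compact and quasi-separated. We write $\SH(X)$ for the stable
motivic $\infty$-category of $X$ and use its six operations (\cite{Ayo}, \cite{CD}). We put
$E\tw q=E(q)[2q]$. An \emph{absolute spectrum} is an object $E$ of $\SH(\ZZ)$. Its pullback
to $X$ is $E_X$, and $E^{p,q}(X)=\Hom(\one_X,E_X(q)[p])$. Rings and modules are taken in
the homotopy category, while \emph{strict} refers to $E_\infty$-rings and modules over
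them. Given a ring morphism $\varphi\colon E\to F$, a \emph{$\varphi$-morphism} is an
$E$-linear map from an $E$-module to $F$.

\subsection{Motivic cohomology and connective $K$-theory}

The strict ring spectrum $\KGL$ satisfies $\KGL^{2q-i,q}(X)=KH_i(X)$ (\cite{Cis},
\cite{Hoy20}). Let $\beta$ be the Bott element. The orientation
$c_1(L)=\beta^{-1}(1-[L^*])$ has formal group law $x+y-\beta xy$, and it is given by a
strict morphism $\MGL\to\KGL$ (\cite[\S 6]{HJNTY}).

Let $\kgl$ be the effective cover of $\KGL$ in $\SH(\ZZ)$ and let $\HZ=s_0\KGL$ be its zero
slice. Since $\MGL$ is effective, $\kgl$ and $\HZ$ are strict $\MGL$-algebras. We have
$\KGL=\kgl[\beta^{-1}]$ and a distinguished triangle
\begin{equation}\label{triangle}
\kgl\tw1\xrightarrow{\ \beta\ }\kgl\longrightarrow\HZ .
\end{equation}
Motivic cohomology is $H^p_{\mathcal M}(X,\ZZ(q))=\HZ^{p,q}(X)$.

\begin{teo}[{\cite[Theorem 1.1 and \S 1.2]{BEM}}]\label{BEM}
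For every scheme $X$, the spectrum $\HZ_X$ is the zero slice of both $\one_X$ and $\KGL_X$.
In particular $\HZ^{p,q}(X)=0$ for $q<0$. The motivic complexes of weights $0$ and $1$ are
$R\Gamma_{\mathrm{cdh}}(X,\ZZ)$ and, through $c_1$, $R\Gamma_{\mathrm{cdh}}(X,\GG_m)[-1]$.
\end{teo}

On smooth schemes over a field or over $\ZZ$ these groups are the higher Chow groups
(\cite{Spi18}, \cite{BEM}). Thus $\HZ^{2q,q}(\Spec\ZZ)$ is $\ZZ$ for $q=0$ and vanishes
otherwise, and $\HZ^{p,q}(U)=0$ when $U$ is smooth over $\ZZ$ and $p>q+\dim U$.

For $x\in\kgl^{2q-i,q}(X)$ we denote by $\bar x$ its image in $KH_i(X)$. By
(\ref{triangle}) and Theorem \ref{BEM}, the map $x\mapsto\bar x$ is bijective for
$q\leq 0$.

Let $\LL=\bigoplus\LL_q$ be the Lazard ring. Given a morphism $\MGL\to M$, each
$u\in\LL_q$ gives a map $\one\tw q\to M$, and hence a map of slices $\HZ\tw q\to s_qM$. We
call a family in $\LL_q$ a \emph{basis} of $s_qM$ if the sum of these maps is an
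isomorphism. We need the Hopkins-Morel theorem in the following form, which follows from
the usual one by \cite[\S 4]{Spi10}.

\begin{teo}[{\cite[Theorem 7.2]{BH}}]\label{HM}
In $\SH(\ZZ)$, a $\ZZ$-basis of $\LL_q$ is a basis of $s_q\MGL$.
\end{teo}

\subsection{Chern classes}

On the category of schemes of finite type over $\ZZ$, let $\K^q$ and $\HH^n$ be the
presheaves of spaces defined by $\kgl\tw q$ and $\HZ\tw n$. They are $\AA^1$-invariant cdh
sheaves, with $\pi_i\K^q(X)=\kgl^{2q-i,q}(X)$ and $\pi_i\HH^n(X)=\HZ^{2n-i,n}(X)$ for
$i\geq0$. We write $[\K^q,\HH^n]$ for the group of homotopy classes of maps. Let
$\mathrm{Gr}$ be the infinite Grassmannian.

\begin{lema}\label{torsionfree}
We have $[\K^0,\HH^n]=\HZ^{2n,n}(\ZZ\times\mathrm{Gr})$. The group $[\K^q,\HH^n]$ is
torsion free for $q=0,1,2$.
\end{lema}

\demo The sheaf $\K^0=\Omega^\infty KH$ is the cdh sheafification of $\Omega^\infty K$
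(\cite[6.3]{KST}). On affine schemes $\Omega^\infty K$ is left Kan extended from smooth
$\ZZ$-algebras (Bhatt and Lurie, see \cite[Appendix A]{EHKSY}). On smooth $\ZZ$-schemes it
is motivically equivalent to $\ZZ\times\mathrm{Gr}$ (\cite[4.3.13]{MV}). This gives the
first claim. The group obtained is a product of copies of the degree $n$ part of
$\ZZ[c_1,c_2,\dots]$, so it is torsion free.

By (\ref{triangle}), $\K^{q+1}$ is the fiber of the map of infinite loop spaces
$\K^q\to\HH^q$. By Theorem \ref{BEM}, $\HH^0$ and $\HH^1$ are the cdh sheafifications of
$\ZZ$ and $B\GG_m$. Hence for $q=0$ and $q=1$ this map has a section, induced by
$k\mapsto k\cdot 1$ and by $L\mapsto c_1^{\kgl}(L)$ respectively. So $\K^1$ and $\K^2$ are
retracts of $\K^0$.
\qed

Since $\HH^n$ is grouplike, a class in $[\K^q,\HH^n]$ that vanishes at the base point is
represented by a unique class of pointed maps, and so acts on all homotopy groups. In this
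way we get the Chern classes $c_n$ for $n\geq 1$ and the Newton classes
$$
\ns_n\colon KH_i(X)\longrightarrow\HZ^{2n-i,n}(X),\qquad i,n\geq0,
$$
where $\ns_0$ is the rank. They extend to arbitrary schemes by noetherian approximation,
because both theories commute with limits along affine morphisms. For $i,n>0$ one has
$\ns_n=(-1)^{n-1}n\,c_n$, and $\ch_n=\ns_n/n!$ is the usual higher Chern character
(\cite{Gil}, \cite{Rio}).

We shall use that $D_jD_k$ divides $D_{j+k}$ and that $(j+1)!$ divides $D_j$. Moreover,
$D_r$ is the exact denominator of the Todd polynomial $\Td_r$ (\cite[1.7.3]{Hir}).

\subsection{The integral Chern character}

Consider the graded ring
$$
R=\bigoplus_{r\geq0}\ZZ\cdot\frac{t^r}{D_r}\subset\QQ[t].
$$
Let $\ZZ[b]=\ZZ[b_1,b_2,\dots]$, with $b_i$ of degree $i$, and put
$\exp(x)=x+\sum b_ix^{i+1}$. Let $h\colon\LL\to\ZZ[b]$ classify the formal group law with
exponential $\exp$. Define $\phi\colon\ZZ[b]\to\QQ[t]$ by $\phi(b_i)=(-t)^i/(i+1)!$, so that
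$\phi$ sends $\exp(x)$ to $(1-e^{-tx})/t$. Then $\phi h\colon\LL\to\ZZ[t]$ classifies the
law $x+y-txy$.

The image of $\phi$ is $R$. It is contained in $R$ because $(i+1)!$ divides $D_i$.
Conversely, for a prime $p$ and $k=\lfloor r/(p-1)\rfloor$, the coefficient of
$\phi(b_{p-1}^k\,b_1^{r-k(p-1)})$ has $p$-adic valuation $-k$.

\begin{lema}\label{generators}
There are polynomial generators $a_i\in\LL_i$, integers $e_i$ and homogeneous elements
$z_i\in\ZZ[b]$ such that:
\begin{enumerate}
\item $\phi h(a_1)=t$, and for $i\geq2$ we have $h(a_i)=e_iz_i$ and $\phi(z_i)=0$.
\item Every $Q_n=\ZZ[b]/(z_2,\dots,z_n)$ is a free abelian group, on which $z_{n+1}$ acts
injectively.
\item $\phi$ induces an isomorphism $\ZZ[b]/(z_2,z_3,\dots)\simeq R$.
\end{enumerate}
\end{lema}

\demo Write $\equiv$ for congruence modulo decomposables. By Lazard's theorem
(\cite[II.7]{Ada74}) there exist $a_i\in\LL_i$ with $h(a_i)\equiv pb_i$ when $i+1$ is a
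power of a prime $p$, and $h(a_i)\equiv b_i$ otherwise. Any such family, up to signs,
consists of polynomial generators. Take $a_1$ to be minus the coefficient of $xy$ in the
universal law, so that $\phi h(a_1)=t$. We now modify the other generators.

Suppose that $i+1=p^k$ with $k\geq2$. Let $v_j\in\LL_j$ be the coefficient of $x^{j+1}$ in
the $p$-series. Since $h$ sends this series to $\exp(p\exp^{-1}x)$, the element $h(v_j)$ is
divisible by $p$ and $h(v_j)\equiv(p^{j+1}-p)b_j$. Also $\phi h(v_{p-1})=(-t)^{p-1}$. Replace
$a_i$ by $p^ia_i-v_i$, and then subtract an integer multiple of the decomposable element
$v_{p-1}^{i/(p-1)}$ so as to get $\phi h(a_i)=0$. Now $h(a_i)\equiv pb_i$ and $h(a_i)$ is
divisible by $p$. Set $e_i=p$.

For every other $i\geq2$, subtract from $a_i$ a multiple of $a_1^i$ so that
$\phi h(a_i)=0$, and set $e_i=1$. In both cases put $z_i=h(a_i)/e_i$. This gives 1. Note
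that $z_i\equiv(i+1)b_i$ if $i+1$ is prime, and $z_i\equiv b_i$ otherwise.

Fix a prime $p$. The elements $b_1$, $b_{p-1}$ and the $z_i$ with $i\neq p-1$ are
polynomial generators of $\ZZ_{(p)}[b]$ (if $p=2$ the first two coincide). If $p$ is odd
then, modulo $z_2,\dots,z_{p-2}$, we have $z_{p-1}=pb_{p-1}+cb_1^{p-1}$ with
$c\in\ZZ_{(p)}$. Applying $\phi$ gives $1/(p-1)!+c/2^{p-1}=0$, so $c$ is a unit. It follows
that $z_2,z_3,\dots$ is a regular sequence in $\FF_p[b]$ for every $p$. The groups $Q_n$
are finitely generated in each degree, so 2 follows by induction on $n$.

Finally, $\ZZ[b]/(z_2,z_3,\dots)$ is torsion free by 2, and rationally it is $\QQ[b_1]$.
Hence $\phi$ is injective on it, and we have already seen that the image is $R$.
\qed

For a graded free abelian group $V$ put $\HZ\otimes V=\bigoplus_r\HZ\tw r\otimes V_r$. The
computation of $\HZ^{2q,q}(\Spec\ZZ)$ shows that $V\mapsto\HZ\otimes V$ is a fully faithful
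monoidal functor to the homotopy category of strict $\HZ$-modules. In particular
$\HZ_R=\HZ\otimes R$ is an absolute ring spectrum. We orient it by $c_1^{\HZ}$. Its classes
of bidegree $(p,q)$ on $X$ are the finite sums $\sum x_r\,t^r/D_r$ with
$x_r\in\HZ^{p+2r,q+r}(X)$. In $\SH(\ZZ)$ the sum $\HZ_R=\bigoplus\HZ\tw r$ is also a
product, because $\HZ^{p+2r,q+r}(U)=0$ for $U$ smooth and $r\gg0$.

The Thom isomorphism identifies the strict ring $A=\HZ\wedge\MGL$ with $\HZ\otimes\ZZ[b]$,
as a ring in the homotopy category. Under this identification
$c_1^{\MGL}=\exp(c_1^{\HZ})$, and $\MGL\to A$ induces $h$ (\cite[\S 6]{Hoy15}). Composing
with $\HZ\otimes\phi$ we obtain a morphism of ring spectra
$$
\varphi\colon\MGL\to\HZ_R,\qquad \varphi(c_1^{\MGL})=\frac{1-e^{-tx}}{t},\quad x=c_1^{\HZ}.
$$

\begin{teo}\label{theta}
There is a $\varphi$-morphism $\theta\colon\kgl\to\HZ_R$ with $\theta(1)=1$.
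\end{teo}

\demo Consider the strict modules
$$
M_n=\MGL/a_2\wedge_{\MGL}\cdots\wedge_{\MGL}\MGL/a_n,\qquad
P_n=A/z_2\wedge_A\cdots\wedge_AA/z_n,
$$
with $M_1=\MGL$ and $P_1=A$, and let $M$ and $P$ be their colimits. The relation
$h(a_i)=e_iz_i$ gives a map $A/h(a_i)\to A/z_i$ of $A$-modules under $A$. Taking products
we get a map of $\MGL$-modules $M\to P$ which preserves the unit.

We claim that $A\to P_n$ is $\HZ\otimes(\ZZ[b]\to Q_n)$. Assume this for $n$. By full
faithfulness, the action of $z_{n+1}$ on $P_n$ is induced by its action on $Q_n$. That
action is a split injection with cokernel $Q_{n+1}$ by Lemma \ref{generators}, which gives
the claim for $n+1$. In the limit $P\simeq\HZ_R$. By full faithfulness again, the action
$A\wedge_{\HZ}P\to P$ is the one induced by $\phi$. So we have a $\varphi$-morphism
$M\to\HZ_R$.

For $i\geq2$ the element $a_i$ maps to zero in $\kgl$, and $a_1$ maps to $\beta$. Hence the
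unit extends to maps $\MGL/a_i\to\kgl$. Multiplying them gives a map of $\MGL$-modules
$M\to\kgl$. By Theorem \ref{HM} and induction on $n$, the monomials of degree $q$ in
$a_1,a_{n+1},a_{n+2},\dots$ form a basis of $s_qM_n$. Indeed, multiplication by $a_{n+1}$
maps these bases injectively into one another. Therefore $a_1^q$ is a basis of $s_qM$ for
$q\geq0$. It is also a basis of $s_q\kgl$, by Theorem \ref{BEM} and Bott periodicity.

The cofiber $C$ of $M\to\kgl$ is thus effective with vanishing slices. So $C$ and
$\MGL\wedge C$ are $q$-effective for every $q$, and they admit no nonzero map to any shift
of $\HZ_R=\prod\HZ\tw r$. The vanishing for $C$ shows that $M\to\HZ_R$ extends uniquely to
$\kgl$. The vanishing for $\MGL\wedge C$ shows that the extension is a $\varphi$-morphism.
\qed

We fix such a $\theta$ and write $\theta=\sum\theta_r\,t^r/D_r$, with
$\theta_r\colon\kgl\to\HZ\tw r$ and $\theta_r=0$ for $r<0$. Since $\varphi(a_1)=t$,
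linearity gives an equality of maps of spectra
\begin{equation}\label{bott}
\theta_r\circ\beta^k=\frac{D_r}{D_{r-k}}\,\theta_{r-k}\qquad(k\geq0).
\end{equation}

\begin{propo}\label{newton}
Let $q\leq2$ and $n,i\geq0$, and let $N$ be a common multiple of $n!$ and $D_{n-q}$. For
every scheme $X$ and every $x\in\kgl^{2q-i,q}(X)$,
$$
\frac{N}{D_{n-q}}\,\theta_{n-q}(x)=\frac{N}{n!}\,\ns_n(\bar x).
$$
\end{propo}

\demo Suppose that $q=0$. We show that $\theta_n=(D_n/n!)\,\ns_n$ in $[\K^0,\HH^n]$. By
Lemma \ref{torsionfree} it suffices to check this on virtual bundles over Grassmannians.
Both sides are additive, so the splitting principle reduces us to a line bundle $L^*$. Its
class is the image of $1-a_1c_1^{\MGL}(L)$. Hence $\theta([L^*])=e^{-tc_1^{\HZ}(L)}$, as
required.

For $q<0$ we can write $x=\beta^{-q}x_0$ with $x_0$ of weight zero, and (\ref{bott})
applies. For $q=1,2$ the difference of the two sides is an element of $[\K^q,\HH^n]$. By
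(\ref{bott}) and the case $q=0$ it is killed by $D_n$, so it vanishes by Lemma
\ref{torsionfree}.
\qed

From (\ref{bott}) and the proposition we see that $\theta_r(x)=D_r\ch_{q+r}(\bar x)$ modulo
torsion, for every $q$ and every $i\geq0$.

\section{Gysin morphism}

Lci morphisms are understood as in \cite[VIII]{SGA6}. In this section smooth and lci
morphisms are separated, of finite presentation and of constant relative dimension. The
virtual tangent bundle $T_f$ is the class of the dual of the cotangent complex.

\subsection{Smooth affine charts}

\begin{defi}
A smooth morphism $\pi\colon W\to Y$ is \textbf{split} if the counit
$\pi_\sharp\one_W\to\one_Y$ has a section. A \textbf{chart} is a split smooth morphism with
$W$ an affine scheme.
\end{defi}

Split morphisms are stable under composition and under arbitrary base change.

\begin{teo}\label{chart}
Every scheme admits a chart.
\end{teo}

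\demo Any scheme is affine over a scheme of finite type over $\ZZ$ (\cite[C.9]{TT}), so we
may assume that $Y$ is of finite type over $\ZZ$. Call $\rho\colon J\to Y$ \emph{acyclic}
if $F\to\rho_*\rho^*F$ is an isomorphism for all $F\in\SH(Y)$. Acyclic morphisms are stable
under composition and under restriction to open subsets of $Y$. Torsors under vector
bundles are acyclic.

We first construct an acyclic $\rho\colon J\to Y$ with $J$ affine of finite type, by
induction on the size of an affine cover of $Y$. Write $Y=U\cup V$, with $U$ affine and with
an acyclic $J_V\to V$ already given. The preimage of $U\cap V$ in $J_V$ is quasi-affine. By
Jouanolou's trick (\cite[4.4]{Wei}) it carries a vector bundle torsor $J'$ which is affine,
and $J'\to U\cap V$ is acyclic. A closed embedding $J'\to\AA^e$ induces closed immersions of
$J'$ into $\AA^e_U$ and into $\AA^e_{J_V}$. Let $J$ be the union of these two schemes glued
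along $J'$. It is affine of finite type, and it is a pushout in the category of schemes
(\cite{Fer}). We obtain a morphism from the left square to the right one:
$$
\xymatrix{J'\ar[r]\ar[d]&\AA^e_U\ar[d]&&U\cap V\ar[r]\ar[d]&U\ar[d]\\
\AA^e_{J_V}\ar[r]&J&&V\ar[r]&Y.}
$$
For $F\in\SH(Y)$, the functor $(g\colon Z\to Y)\mapsto g_*g^*F$ takes both squares to
cartesian squares, by descent for closed covers and for open covers respectively. The
morphism is acyclic at three vertices, hence so is $\rho\colon J\to Y$.

A closed embedding of $J$ in an affine space $\AA^l$ makes $J$ a closed subscheme of an open
subset $\Omega\subset\AA^l_Y$. By \cite[Theorem 1.2]{AHHR}, an affine closed subscheme of a
quasi-separated scheme has an affine \'etale neighborhood. That is, there is an \'etale
morphism $W\to\Omega$ with $W$ affine and $W\times_\Omega J=J$. So $\rho$ factors through the
smooth morphism $\pi\colon W\to Y$. Therefore
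$\Hom(\one_Y,F)\to\Hom(\pi_\sharp\one_W,F)$ is injective for every $F$. Taking for $F$ the
cofiber of the counit, we see that the counit has a section.
\qed

\begin{lema}\label{descent}
Let $\pi\colon W\to Y$ be split and let $p_1,p_2\colon W\times_YW\to W$ be the projections.
For $F\in\SH(Y)$ and $Z$ smooth over $Y$ write $F(Z)=\Hom(\one_Z,F|_Z)$. Then the sequence
$$
0\to F(Y)\xrightarrow{\pi^*}F(W)\xrightarrow{p_1^*-p_2^*}F(W\times_YW)
$$
is exact.
\end{lema}

\demo Let $\epsilon$ be the counit and $\sigma$ a section. Injectivity is clear. If
$\alpha\colon\pi_\sharp\one_W\to F$ satisfies
$\alpha(1\wedge\epsilon)=\alpha(\epsilon\wedge1)$, composing with $1\wedge\sigma$ gives
$\alpha=(\alpha\sigma)\epsilon$.
\qed

\begin{obser}\label{classes}
For a chart, $W$ and $W\times_YW$ are quasi-affine, so their perfect complexes define
virtual vector bundles. By the lemma, characteristic classes of virtual vector bundles in an
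oriented theory extend uniquely to perfect complexes on $Y$, compatibly with pullback. For
$\HZ$ these are the classes of Section 1.2, since $\pi^*$ is injective.
\end{obser}

\subsection{The lci case}

\begin{parra}\label{DJK}
For $f\colon Y\to X$ separated of finite presentation and an absolute ring spectrum $E$, put
$$
E^{p,q}(Y/X)=\Hom(f_!\one_Y,E_X(q)[p])=\Hom(\one_Y,f^!E_X(q)[p]).
$$
These groups have base change maps and associative products
$E(Z/Y)\times E(Y/X)\to E(Z/X)$. A morphism is \emph{smoothable} if it is a closed immersion
followed by a smooth morphism. A morphism of finite type with affine source factors through
an immersion into $\AA^l_X$ (\cite[Tag 04II]{Sta}), so it is smoothable.

Let $E$ be oriented. By \cite[\S\S 3, 4]{DJK} (see also \cite{Deg}), a smoothable lci
morphism $f$ of relative dimension $d$ has a fundamental class $\eta_f\in E^{-2d,-d}(Y/X)$
with the following properties.
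\begin{enumerate}
\item[(a)] $\eta_{fg}=\eta_g\cdot\eta_f$ when $f$, $g$ and $fg$ are smoothable.
\item[(b)] The classes are stable under Tor-independent base change. For regular immersions
they satisfy the excess intersection formula, and the class of a zero section is the Thom
class.
\item[(c)] For $\pi\colon W\to Y$ smooth, multiplication by $\eta_\pi$ from $E(Y/X)$ to
$E(W/X)$ is the restriction $\pi^*$ for $F=f^!E_X$, followed by the purity and Thom
isomorphisms.
\item[(d)] Let $\psi\colon(E,c_1)\to(E',c_1')$ be a ring morphism with
$\psi(c_1)=G(c_1')\,c_1'$. Then $\psi(\eta_f)=G^{-1}_\times(T_f)\cdot\eta'_f$, where
$G^{-1}_\times$ is the multiplicative class of the series $1/G$.
\end{enumerate}
If $p\colon X'\to X$ is smooth, with base change $p'\colon Y'\to Y$, then naturality of the
counit $p_\sharp p^*\to\mathrm{id}$ gives
\begin{equation}\label{commute}
p^*(\gamma)\cdot\eta_p=\eta_{p'}\cdot\gamma\qquad\mbox{for all }\gamma\in E(Y/X).
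\end{equation}
\end{parra}

Fundamental classes without smoothability were constructed by Khan \cite{Kha} by means of
stacks. Charts give a direct construction, together with the characterization we need.

\begin{teo}\label{fundamental}
Let $E$ be an oriented absolute ring spectrum and let $f\colon Y\to X$ be any lci morphism.
There is a unique $\eta_f\in E^{-2d,-d}(Y/X)$ such that
$\eta_\pi\cdot\eta_f=\eta_{f\pi}$ for every smooth $\pi\colon W\to Y$ with $f\pi$ smoothable.
These classes are compatible with composition and with Tor-independent base change, and they
satisfy (d).
\end{teo}

\demo By (a), (c) and Lemma \ref{descent}, for $\pi$ split we have an exact sequence
$$
0\to E(Y/X)\xrightarrow{\ \eta_\pi\cdot\ }E(W/X)
\xrightarrow{(\eta_{p_1}-\eta_{p_2})\cdot}E(W\times_YW/X).
$$
Fix a chart $\pi$, and let $\pi'\colon W'\to Y$ be smooth with $f\pi'$ smoothable. As $W$
immerses in some $\AA^l_Y$, the scheme $W\times_YW'$ immerses in $\AA^l_{W'}$, so it is
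smoothable over $X$. Take first $\pi'=\pi$. Then (a) gives
$\eta_{p_1}\eta_{f\pi}=\eta_{p_2}\eta_{f\pi}$, so there is a unique $\eta_f$ with
$\eta_\pi\eta_f=\eta_{f\pi}$. For general $\pi'$, with projections $p_1,p_2$ from
$W\times_YW'$, we have
$$
\eta_{p_2}\eta_{\pi'}\eta_f=\eta_{p_1}\eta_\pi\eta_f=\eta_{p_1}\eta_{f\pi}
=\eta_{p_2}\eta_{f\pi'}.
$$
We may cancel $\eta_{p_2}$ because $p_2$ is split. This proves existence and uniqueness.

Let $g\colon Z\to Y$ be lci, and choose a chart $W''\to Z\times_YW$. Denote by
$\pi''\colon W''\to Z$ and $u\colon W''\to W$ the induced morphisms. Then $\pi''$ is split,
$u$ is lci and $g\pi''=\pi u$. Since $W$ and $W''$ are affine, (a) gives
$$
\eta_{\pi''}\eta_g\eta_f=\eta_{\pi u}\eta_f=\eta_u\eta_\pi\eta_f=\eta_u\eta_{f\pi}
=\eta_{fg\pi''}=\eta_{\pi''}\eta_{fg},
$$
and we cancel $\eta_{\pi''}$. Base change follows in the same way, since a base change of
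$\pi$ is split and a base change of $f\pi$ is smoothable.

Finally, apply $\psi$ to $\eta_\pi\eta_f=\eta_{f\pi}$, and use (d) for $\pi$ and $f\pi$.
Since $T_{f\pi}=T_\pi+\pi^*T_f$, relation (\ref{commute}) yields
$\eta'_\pi\cdot\psi(\eta_f)=\eta'_\pi\cdot G^{-1}_\times(T_f)\cdot\eta'_f$. Cancelling
$\eta'_\pi$ gives (d) for $f$.
\qed

\begin{defi}
Let $f\colon Y\to X$ be a proper lci morphism of relative dimension $d$ and let $M$ be an
absolute module over an oriented ring spectrum $E$. The \textbf{Gysin morphism} is
$$
f_*M_Y\tw d\simeq f_*\one_Y\tw d\wedge M_X\xrightarrow{\eta_f\wedge1}E_X\wedge M_X\to M_X .
$$
It induces $f_*\colon M^{p,q}(Y)\to M^{p-2d,q-d}(X)$.
\end{defi}

These maps are functorial in $f$ and commute with morphisms of modules. By (d), they do not
change if $M$ is regarded as an $\MGL$-module through the orientation. For projective $f$
they agree with those of \cite{Nav}, by the uniqueness theorem \cite[2.34]{Nav}.

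\subsection{Direct image of perfect complexes}

Let $f\colon Y\to X$ be proper and lci. The functor $Rf_*$ preserves perfect complexes
(\cite{Toe}), commutes with flat base change and satisfies the projection formula. It
therefore induces a map
$$
KH(Y\times_X-)\longrightarrow KH(-)
$$
of modules over the presheaf $KH$ on smooth $X$-schemes. Strict $\KGL_X$-modules are the
same as Bott periodic modules over this presheaf among $\AA^1$-invariant Nisnevich sheaves
of spectra (\cite[\S\S 3, 5]{Hoy20}). So we obtain a $\KGL_X$-linear map
$f_*\KGL_Y\to\KGL_X$, that is, a class
$$
\kappa_f\in\KGL^{0,0}(Y/X).
$$
By construction $\kappa_{fg}=\kappa_g\cdot\kappa_f$, and $\kappa_f$ is stable under smooth
base change. In this subsection $\eta_f$ is the class for $\KGL$, and we omit powers of
$\beta$.

The case of immersions is classical (compare \cite[2.35]{Nav}). We recall the argument.

\begin{lema}\label{immersion}
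If $i\colon Z\to X$ is a regular immersion, then $\kappa_i=\eta_i$.
\end{lema}

\demo The group $\KGL^{0,0}(Z/X)$ is $KH_0$ of $X$ with supports in $Z$, and $\kappa_i$ is
the class of the perfect complex $\O_Z$. In codimension one, $Z$ is the zero locus of a
regular section of a line bundle $L$. Both classes are then the pullback along this section
of the Thom class of $L$, which is the class of the Koszul complex.

In codimension $n>1$, let $b\colon B\to X$ be the blow-up of $Z$, let $j\colon P\to B$ be the
exceptional divisor, and let $V$ be the excess bundle on $P$, of rank $n-1$. By cdh descent
and the projective bundle theorem, $b^*$ is injective on cohomology with supports
(\cite[2.6]{Nav}). The excess formula gives $b^*\eta_i=c_{n-1}(V)\cdot\eta_j$. On the other
hand, the homology sheaves of $Lb^*\O_Z$ are the perfect complexes $j_*\Lambda^kV^*$
(\cite[VII]{SGA6}, \cite{Tho}). Hence
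$$
b^*\kappa_i=\sum_k(-1)^k[\Lambda^kV^*]\cdot\kappa_j=c_{n-1}(V)\cdot\kappa_j,
$$
and we are reduced to codimension one.
\qed

\begin{teo}\label{comparison}
For every proper lci morphism $f\colon Y\to X$ we have $\kappa_f=\eta_f$. Consequently the
Gysin morphism $KH_i(Y)\to KH_i(X)$ is $Rf_*$, for all $i\in\ZZ$.
\end{teo}

\demo Choose a chart $\pi\colon W\to Y$, and factor $f\pi$ as a closed immersion $k$
followed by a smooth morphism $p$. Form the diagram
$$
\xymatrix{W\ar[r]^-j\ar[dr]_k&Y\times_XX'\ar[r]^-{p'}\ar[d]^{f'}&Y\ar[d]^f\\
&X'\ar[r]^p&X}
$$
with $p'j=\pi$. The immersion $k$ is regular because $f\pi$ is lci. The morphism $j$ is a
closed immersion because $f'$ is separated, and it is regular because its source and target
are smooth over $Y$. Now $j$, $f'$ and $k$ are proper and lci, so
$\kappa_k=\kappa_j\cdot p^*(\kappa_f)$. Lemma \ref{immersion} and (\ref{commute}) give
$$
\eta_\pi\cdot\eta_f=\eta_k\cdot\eta_p=\eta_j\cdot p^*(\kappa_f)\cdot\eta_p
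=\eta_j\cdot\eta_{p'}\cdot\kappa_f=\eta_\pi\cdot\kappa_f .
$$
Multiplication by $\eta_\pi$ is injective, so $\eta_f=\kappa_f$.
\qed

\section{Riemann-Roch theorem}

In this section $f\colon Y\to X$ is a proper lci morphism of relative dimension $d$. We begin
with the general statement for modules, which extends \cite[3.5 and 3.7]{Nav} to proper
morphisms.

\begin{teo}[Motivic Riemann-Roch]\label{motivic}
Let $(F,c_1')$ be an oriented absolute ring spectrum and let $\psi\colon\MGL\to F$ be a ring
morphism, with $\psi(c_1)=G(c_1')\,c_1'$. Let $M$ be an absolute $\MGL$-module and
$\Phi\colon M\to F$ a $\psi$-morphism. Then the square
$$
\xymatrix{f_*M_Y\tw d\ar[r]\ar[d]_{G^{-1}_\times(T_f)\Phi}&M_X\ar[d]^\Phi\\
f_*F_Y\tw d\ar[r]&F_X}
$$
commutes in $\SH(X)$, where the rows are the Gysin morphisms.
\end{teo}

\demo The upper row is multiplication by $\eta_f$. Since $\Phi$ is a $\psi$-morphism, its
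composite with $\Phi$ is $\Phi$ followed by multiplication by $\psi(\eta_f)$. By Theorem
\ref{fundamental} we have $\psi(\eta_f)=G^{-1}_\times(T_f)\cdot\eta'_f$.
\qed

\begin{teo}[Connective Riemann-Roch]\label{connective}
For all $p,q,r\in\ZZ$ and $x\in\kgl^{p,q}(Y)$, the identity
$$
\theta_r(f_*x)=f_*\Bigl(\sum_{j+k=r}\frac{D_r}{D_jD_k}\,\td_k(T_f)\cdot\theta_j(x)\Bigr)
$$
holds in $\HZ^{p+2(r-d),\,q+r-d}(X)$. The sum is over $j,k\geq0$.
\end{teo}

\demo Apply Theorem \ref{motivic} to $\varphi$ and $\theta$. Here $1/G(x)=tx/(1-e^{-tx})$.
Its multiplicative class is $\sum\td_k\,t^k/D_k$. Indeed, this is an identity of symmetric
functions over the torsion free ring $R$, so it holds for virtual bundles, and by Remark
\ref{classes} it holds for $T_f$. Now take the coefficient of $t^r/D_r$.
\qed

\begin{teo}[Integral Riemann-Roch]\label{main}
Let $n,i\geq0$ and $a\in KH_i(Y)$. Let $N$ be a common multiple of $n!$ and $D_m$, where
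$m=\max(n+d,n-2)$. Then
$$
\frac{N}{n!}\,\ns_n(Rf_*a)=f_*\Bigl(\sum_{j+k=n+d}\frac{N}{j!\,D_k}\,\td_k(T_f)\cdot\ns_j(a)\Bigr)
$$
in $H^{2n-i}_{\mathcal M}(X,\ZZ(n))$. If $i>0$, or if $a$ has rank zero, the same holds with
$m=\max(n+d-1,n-2)$, omitting the term $j=0$.
\end{teo}

\demo Put $q=0$ for the first assertion and $q=1$ for the second. There is
$x\in\kgl^{2q-i,q}(Y)$ with $\bar x=a$. For $q=1$ this follows from (\ref{triangle}), since
$a$ maps to zero in $\HZ^{-i,0}(Y)$. By Proposition \ref{newton},
$\theta_j(x)=\frac{D_j}{(j+q)!}\ns_{j+q}(a)$ for all $j\geq0$.

Let $c=q-d$ and $r=n-c$, and consider $y=f_*x\in\kgl^{2c-i,c}(X)$. The map $\kgl\to\KGL$ is
$\MGL$-linear, so $\bar y=Rf_*a$ by Theorem \ref{comparison}. Theorem \ref{connective} reads
\begin{equation}\label{step}
\theta_r(y)=f_*\Bigl(\sum_{j+k=n+d,\ j\geq q}\frac{D_r}{j!\,D_k}\,\td_k(T_f)\cdot\ns_j(a)\Bigr).
\end{equation}
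Put $c'=\min(c,2)$, so that $m=n-c'\geq r$. Apply Proposition \ref{newton} to the class
$\beta^{c-c'}y$, which has weight $c'$, and use (\ref{bott}):
$$
\frac{N}{n!}\,\ns_n(Rf_*a)=\frac{N}{D_m}\,\theta_m(\beta^{c-c'}y)=\frac{N}{D_r}\,\theta_r(y).
$$
Together with (\ref{step}) this is the formula.
\qed

The next proposition shows that the Todd denominators cannot be lowered, even if one allows
a different polynomial on the right hand side and ignores torsion.

\begin{propo}\label{sharp}
Fix a field $k$ and integers $n\geq0$, $d\geq-n$ and $N$. Let $P$ be an integral polynomial
in the Chern classes, homogeneous of degree $n+d$. Suppose that
$$
N\ch_n(Rf_*\O_Y)=f_*P(T_f)\quad\mbox{in }CH^n(X)_\QQ
$$
for all morphisms $f\colon Y\to X$ of relative dimension $d$ between smooth projective
$k$-varieties. Then $D_{n+d}$ divides $N$.
\end{propo}

\demo Let $Y$ be a product of projective spaces of total dimension $n+d$, and let
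$f\colon Y\to\PP^n$ be constant with value a rational point. Then $T_f$ and $T_Y$ have the
same Chern classes. Taking degrees,
$$
\int_YP(T_Y)=N\chi(\O_Y)=N\int_Y\Td_{n+d}(T_Y).
$$
The matrix of Chern numbers of such products is invertible over $\QQ$ (\cite{Hir}). Hence
$P=N\Td_{n+d}$, and the exact denominator of $\Td_{n+d}$ is $D_{n+d}$.
\qed

Since $\theta_{n+d}(f_*1)=D_{n+d}\ch_n(Rf_*\O_Y)$ modulo torsion, the denominators of Theorem
\ref{connective} are optimal for every $d$. Moreover, $N\ch_n$ is an integral polynomial in
the Chern classes only if $n!$ divides $N$. So the first assertion of Theorem \ref{main} is
optimal for $d\geq-2$.

\subsection{Applications}

We first record the rational formula, which is independent of Theorem \ref{HM}.

\begin{coro}\label{rational}
For every proper lci morphism $f\colon Y\to X$, every $i\in\ZZ$ and every $a\in KH_i(Y)$, the
identity $\ch(Rf_*a)=f_*\bigl(\Td(T_f)\cdot\ch(a)\bigr)$ holds in rational motivic cohomology.
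\end{coro}

\demo The Chern character $\KGL\to\bigoplus_{r\in\ZZ}\HZ_\QQ\tw r$ is a ring morphism
(\cite{Rio}, \cite{CD}) which sends $1-[L^*]$ to $1-e^{-c_1(L)}$. Apply Theorems
\ref{motivic} and \ref{comparison}.
\qed

The case $i=0$ of Theorem \ref{main} extends the theorem of Pappas to all characteristics.

\begin{coro}
Let $f\colon Y\to X$ be a projective morphism of relative dimension $d\geq-1$ between smooth
quasiprojective varieties over an arbitrary field. For every coherent sheaf $\mathcal F$ on
$Y$ and every $n\geq0$,
$$
\frac{D_{n+d}}{n!}\,\ns_n(Rf_*\mathcal F)
=f_*\Bigl(\sum_{j+k=n+d}\frac{D_{n+d}}{j!\,D_k}\,\td_k(T_f)\cdot\ns_j(\mathcal F)\Bigr)
\quad\mbox{in }CH^n(X).
$$
\end{coro}
\qed

Finally, let $g\colon X'\to X$ be a morphism. Its relative cohomology $E^{p,q}(g)$ is the
cohomology represented by the fiber of $E_X\to g_*E_{X'}$. Write
$g_Y\colon Y\times_XX'\to Y$ for the base change. The relative Riemann-Roch theorem of
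\cite[\S 3]{Nav} assumes that $g$ is proper or that $f$ is smooth. Neither assumption is
needed.

\begin{coro}
Let $f\colon Y\to X$ be proper and lci, and let $g\colon X'\to X$ be arbitrary. The Gysin
morphism induces maps $f_*\colon E^{p,q}(g_Y)\to E^{p-2d,q-d}(g)$, and Theorem
\ref{connective} and Corollary \ref{rational} hold for relative cohomology. In particular, if
$d,n\geq0$ and $a\in KH_i(g_Y)=\kgl^{-i,0}(g_Y)$ with $i\in\ZZ$, then
$$
\frac{D_{n+d}}{D_n}\,\theta_n(f_*a)
=f_*\Bigl(\sum_{j+k=n+d}\frac{D_{n+d}}{D_jD_k}\,\td_k(T_f)\cdot\theta_j(a)\Bigr)
\quad\mbox{in }\HZ^{2n-i,n}(g).
$$
\end{coro}

\demo Consider the functor sending $F\in\SH(X)$ to the fiber of $F\to g_*g^*F$. Proper base
change for $f$ gives $g_*g^*f_*E_Y\simeq f_*g_{Y*}g_Y^*E_Y$. So the value of this functor at
$f_*E_Y$ represents $E(g_Y)$. Apply the functor to the square of Theorem \ref{motivic}. The
last formula follows from (\ref{bott}) with $k=d$.
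\qed

\end{document}
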